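\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\NN}{N^{\mathrm N}}
\newcommand{\ND}{N^{\mathrm D}}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}

\title{Pólya's Conjecture for Domains of Revolution\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Pólya's conjecture for rotationally symmetric domains with an
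arbitrary profile. The Neumann inequality holds for every bounded open set
in \(\R^d\) that is invariant under the orthogonal group of five of the
coordinates, and the Dirichlet inequality holds with six coordinates in
place of five. We assume no convexity or boundary regularity, and impose no
topological condition. In particular, every solid of revolution satisfies
the Neumann inequality if \(d\ge6\), and both inequalities if \(d\ge7\).
Each bound has an explicit remainder, valid at all energies and of the order
of the second Weyl term. The Neumann theorem for balls in dimensions
\(d\ge5\) is a special case, and a variant of the argument gives the ball
theorem, with a remainder, for \(d=3,4\).

We fix the energy and use angular momentum as the spectral parameter. Both
counting functions are then controlled by traces of a weighted Fourier
multiplier restricted to the profile. The discreteness of the angular
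spectrum causes a loss of boundary order, which we recover by sweeping the
profile outward from the axis. The proof needs neither Bessel phase
estimates nor computer assistance.
\end{abstract}

\tableofcontents

\section{Introduction and main result}

Pólya's conjecture places the Weyl term of a bounded Euclidean domain
between its Dirichlet and Neumann counting functions.
Filonov--Levitin--Polterovich--Sher \cite{FLPS} verified it for the disk and
for Dirichlet balls. Neumann balls in dimensions \(d\ge3\) were settled by
Li \cite{Li} and independently in \cite{FLPSN}, and Li then treated
concentric spherical shells \cite{LiN,LiD}. In all these domains the
variables separate completely. We show that a fixed amount of rotational
symmetry is enough, whatever the shape in the remaining variables.

Let \(\Omega\subset\R^d\) be nonempty, bounded, and open. Denote by
\(\ND_\Omega(E)\) the number of Dirichlet eigenvalues not exceeding \(E\).
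Denote by \(\NN_\Omega(E)\) the supremum of the dimensions of the subspaces
of \(H^1(\Omega)\) on which \(E\|u\|^2-\|\nabla u\|^2\) is positive
definite. If the Neumann spectrum is discrete, as it is for Lipschitz
domains, this is the number of Neumann eigenvalues strictly below \(E\).

Write points of \(\R^d=\R^k\times\R^{d-k}\) as \((y,z)\); the case \(k=d\)
is allowed. We call \(\Omega\) \emph{\(O(k)\)-invariant} if
\((y,z)\in\Omega\) implies \((Uy,z)\in\Omega\) for all \(U\in O(k)\). With
\(\omega_d\) the volume of the unit ball and \(L_d=\omega_d/(2\pi)^d\), put
\[
\cW_\Omega(E):=L_d|\Omega|E^{d/2},
\qquad
\cR_\Omega(E):=L_dE^{d/2}\int_\Omega\eta\bigl(|y|\sqrt E\bigr)\,dy\,dz,
\qquad
\eta(x):=\frac1{65(1+x)} .
\]

\begin{theorem}[Pólya inequalities under rotational symmetry]
\label{thm:main}
Let \(\Omega\subset\R^d\) be a nonempty bounded open set, and let \(E>0\).
\begin{enumerate}
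\item[\rm(i)] If \(d\ge5\) and \(\Omega\) is \(O(5)\)-invariant, then, with
\(y\in\R^5\),
\[
\NN_\Omega(E)\ge\cW_\Omega(E)+\cR_\Omega(E).
\]
\item[\rm(ii)] If \(d\ge6\) and \(\Omega\) is \(O(6)\)-invariant, then, with
\(y\in\R^6\),
\[
\ND_\Omega(E)\le\cW_\Omega(E)-\cR_\Omega(E).
\]
\end{enumerate}
\end{theorem}

By a solid of revolution we mean a nonempty bounded open set that is
\(O(d-1)\)-invariant.

\begin{corollary}[Pólya's conjecture for solids of revolution]
\label{cor:revolution}
Every solid of revolution in \(\R^d\) satisfies the strict Neumann Pólya
inequality if \(d\ge6\), and both strict Pólya inequalities if \(d\ge7\).
\end{corollary}

\begin{proof}
Invariance under \(O(d-1)\) implies invariance under \(O(k)\) for
\(k\le d-1\), and \(\cR_\Omega(E)>0\).
\end{proof}

The corollary covers spheroids of every eccentricity, circular cones,
lenses, dumbbells, solid tori, and eccentric shells. As \(E\to\infty\),
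\[
\cR_\Omega(E)\sim\frac{L_d}{65}\,E^{(d-1)/2}\int_\Omega\frac{dy\,dz}{|y|}.
\]
The two-term Weyl law for the ball shows that this power of \(E\) cannot be
raised. The constant \(1/65\) is not optimized.

For balls we obtain a remainder in every dimension. Set
\(W_d(x):=x^d/\bigl(2^d\Gamma(\frac d2+1)^2\bigr)\).

\begin{theorem}[Neumann balls with a remainder]
\label{thm:balls}
For \(d\ge2\), \(R>0\), \(E>0\), and \(x=R\sqrt E\),
\[
\NN_{B_R^d}(E)\ge W_d(x)\left(1+\frac1{65(1+x)}\right).
\]
\end{theorem}

Without the last factor this is the main theorem of \cite{Li}. The case
\(d=2\) is not new: it follows from the estimate
\begin{equation}
\NN_{B_1^2}(x^2)\ge\frac{x^2}4+\frac{5x}{1008}\qquad(x>0)
\label{eq:disk}
\end{equation}
of He--Jiang--Lin--Wang \cite[Section~1.2]{HJLW}. The cases \(d\ge3\) are
proved below without using any earlier result on balls.

\subsection{Background and the obstruction}

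The conjecture dates from \cite{Polya54}, and it is a theorem for tiling
domains \cite{Polya61,Kellner}. For arbitrary domains the sharp constant is
known for Riesz means of order at least one \cite{Berezin,LiYau,Kroger}.
Laptev \cite{Laptev} deduced that a Pólya inequality passes from a factor of
dimension at least two to a Cartesian product. Other known cases include
planar annuli \cite{FLPSA,DS}, thin products \cite{HW}, and sufficiently
narrow sectors of certain domains of revolution \cite{FS}. Sufficiently
small holes may also be removed from a domain that has a spectral surplus of
boundary order \cite{HJLW}. For balls and shells such a surplus is known at
all energies with a non-explicit constant, and above a threshold with an
explicit one \cite{HJLW,LiN}. In the plane, a recent preprint of Tang and
Wang \cite{TW} announces the Dirichlet inequality for simply connected
domains and lists a Neumann counterpart as in preparation. We have not
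examined that proof, and we do not use it.

In dimensions \(d\ge3\) we know of no earlier result that covers even a
general spheroid. The ball and shell proofs estimate the spectrum of each
angular sector by a Bessel phase. For a general profile, each sector carries
a partial differential operator on an arbitrary open set, and no phase
function is available.

One can instead try Laptev's argument, with the orbit \(S^{k-1}\) in the
role of a factor. Two difficulties arise. The radius of the orbit varies, so
the domain is not a product. More seriously, the counting function of a
sphere oscillates on both sides of its Weyl term. Replacing it by a convex
function costs an error of order \(E^{(d-1)/2}\int_\Omega|y|^{-1}\), with
the wrong sign. Remainders of order \(E^{(d-1)/2}\) relative to the volume
term are known for the Riesz means of the Laplacian; see \cite{Weidl,FL} and
the references there. Here we need a weighted estimate that applies to every
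profile, with a constant large enough to pay for this error.

\subsection{Strategy of the proof}

\paragraph{Angular momentum as spectral parameter.}
At fixed energy, consider the angular eigenvalues at which a sector acquires
one more mode. They are the eigenvalues of a single weighted problem on the
profile, and the count is the sum of a multiplicity staircase over them. For
radial potentials this device goes back to Glaser--Grosse--Martin
\cite{GGM}. For balls it corresponds to the summation by radial levels in
\cite{Li}, where the staircase is also replaced by a convex minorant.

\paragraph{A truncated multiplier.}
Normalize \(E=1\) and put \(r=|y|\). In the spirit of Berezin and Kröger, we
compare the weighted problem with the operator \(r(1+\Delta)_+r\) restricted
to the profile. Its eigenfunctions are the Neumann trial functions, and its
eigenvalues bound the Dirichlet problem. In both cases we are left with an
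upper bound for the trace of a convex function of this operator.

\paragraph{Sweeping from the axis.}
We build the profile in order of increasing \(r\). A newly added point
interacts only with points closer to the axis, and these have smaller
weight. Operator monotonicity allows us to replace them by a full slab. The
result is an inequality in one real variable that involves neither the
profile nor \(d\). In the Neumann case the gain and the loss in this
inequality have coefficients \(6/\pi\) and \(6/\sqrt{10}\), so the proof
closes because \(\pi^2<10\).

\subsection{Further consequences and limitations}

Section \ref{sec:scaling} gives the eigenvalue form of Theorem
\ref{thm:main} and applies it to sets built from finitely many balls and to
tiles of invariant sets. The method does not reach general
\(O(k)\)-invariant sets with \(k\le4\), and so it says nothing about general
solids of revolution in \(\R^3\). For \(k=4\) the relevant convex function
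is cubic, and its derivative is not operator monotone. For \(k=2\) the
staircase has no useful convex minorant.

\subsection{Organization}

Section \ref{sec:reduction} reduces both problems to the profile, and
Section \ref{sec:common} proves the trace inequality. Section
\ref{sec:low} treats balls in dimensions three and four and is not needed
for Theorem \ref{thm:main}. Sections \ref{sec:neumann} and
\ref{sec:dirichlet} prove the two parts of that theorem at \(E=1\), and
Section \ref{sec:scaling} restores the energy. The elementary integrals and
sums are evaluated in Appendix \ref{app}.

We use two results from operator theory. The first is that the square root
is operator monotone, and that operator monotone functions on \([0,\infty)\)
are concave \cite[Chapter~V]{Bhatia}. The second is the
Araki--Lieb--Thirring inequality \cite{Araki}: for bounded operators
\(A,B\ge0\) on a Hilbert space,
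\begin{equation}
\tr(BAB)^{pq}\le\tr(B^pA^pB^p)^q\qquad(p\ge1,\ q>0).
\label{eq:ALT}
\end{equation}
Decimals denote exact rational numbers. The numerical comparisons require
only \(3.1415<\pi<3.1416\) and \(3.625<\Gamma(1/4)<3.626\).

\section{Spectral reduction}
\label{sec:reduction}

\subsection{Separation of the angular variables}

Let \(\Omega\) be \(O(k)\)-invariant with \(k\ge3\), and put \(m=d-k\). The
\emph{profile} of \(\Omega\) is the bounded open set
\[
\Sigma:=\{(|y|,z):(y,z)\in\Omega,\ y\ne0\}\subset(0,\infty)\times\R^m .
\]
If \(m=0\), the variable \(z\) and its dual variable \(\zeta\) are omitted
throughout.

The spherical harmonics of degree \(\ell\) on \(S^{k-1}\) have eigenvalue
\(t_\ell:=\ell(\ell+k-2)\). Their multiplicities \(\kappa_{k,\ell}\) have
partial sums
\begin{equation}
A_k(\ell):=\sum_{i=0}^{\ell}\kappa_{k,i}
=\binom{\ell+k-1}{k-1}+\binom{\ell+k-2}{k-1},
\qquad A_k(-1):=0 .
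\label{eq:A}
\end{equation}
For \(f\in C^1(\R^{1+m})\), define
\[
\fa[f]:=\int_\Sigma\bigl(E|f|^2-|\nabla f|^2\bigr)r^{k-1}\,dr\,dz,
\qquad
\fb[f]:=\int_\Sigma|f|^2r^{k-3}\,dr\,dz .
\]
Let \(Y\) be a normalized harmonic of degree \(\ell\), and let
\(u(y,z)=f(|y|,z)Y(y/|y|)\). On bounded sets, \(u\) is bounded and
\(|\nabla u|\le C/|y|\). Since \(k\ge3\), it follows that
\(u\in H^1(\Omega)\). Polar coordinates in \(y\) give
\begin{equation}
E\|u\|^2-\|\nabla u\|^2=\fa[f]-t_\ell\,\fb[f].
\label{eq:sector}
\end{equation}

\subsection{A lower bound for the Neumann count}

Call a pair \((p,q)\in[0,\infty)\times\R\) \emph{admissible} if
\[
p\,t_\ell-q\le A_k(\ell-1)\qquad\text{for every integer }\ell\ge0 .
\]

\begin{proposition}[Neumann trial inequality]
\label{prop:trial}
Let \(f_1,\dots,f_J\in C^1(\R^{1+m})\) be orthonormal for \(\fb\), and let
\((p_j,q_j)\), \(1\le j\le J\), be admissible. Then
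\[
\NN_\Omega(E)\ge\sum_{j=1}^J\bigl(p_j\,\fa[f_j]-q_j\bigr).
\]
\end{proposition}

\begin{proof}
Choose a \(\fb\)-orthonormal basis \((\tilde f_i)\) of the span of the
\(f_j\) that diagonalizes \(\fa\), and put \(\alpha_i=\fa[\tilde f_i]\).
Consider the functions \(\tilde f_iY\), where \(Y\) runs over orthonormal
bases of the harmonics of all degrees \(\ell\) with \(t_\ell<\alpha_i\). They
are mutually orthogonal for the form \eqref{eq:sector}, which takes the
positive values \(\alpha_i-t_\ell\) on them. Hence
\[
\NN_\Omega(E)\ge\sum_ih(\alpha_i),
\qquad
h(t):=\sum_{\ell:\,t_\ell<t}\kappa_{k,\ell}.
\]
The function \(F(t)=\max_j(p_jt-q_j)\) is convex and nondecreasing. Given
\(t\in\R\), let \(\ell\ge0\) be the least integer with \(t\le t_\ell\). Then
\(h(t)=A_k(\ell-1)\ge F(t_\ell)\ge F(t)\).

The diagonal entries \(\fa[f_j]\) are obtained from the eigenvalues
\(\alpha_i\) by a doubly stochastic matrix. Jensen's inequality therefore
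gives
\[
\sum_ih(\alpha_i)\ge\sum_iF(\alpha_i)\ge\sum_jF(\fa[f_j])
\ge\sum_j\bigl(p_j\fa[f_j]-q_j\bigr).\qedhere
\]
\end{proof}

\subsection{An upper bound for the Dirichlet count}

On \(L^2(\R^{1+m})\), let \(X\) be multiplication by \(r\mathbf 1_\Sigma\),
and let \(M\) be the Fourier multiplier with symbol \((1-|\xi|^2)_+\). Both
operators are bounded and nonnegative. For \(\beta\ge1\), put
\[
K_\beta:=X^\beta M^\beta X^\beta .
\]
This operator is nonnegative and of trace class, because
\(M^{\beta/2}X^\beta\) is Hilbert--Schmidt. We write \(s_1\ge s_2\ge\cdots\)
for the positive eigenvalues of \(K_1\).

\begin{proposition}[Dirichlet comparison]
\label{prop:dir}
Let \(\tilde t_\ell:=(\ell+\frac{k-2}2)^2-\frac14\). The number of Dirichlet
eigenvalues of \(\Omega\) strictly below \(1\) is at most
\[
\sum_j\ \sum_{\ell:\,\tilde t_\ell<s_j}\kappa_{k,\ell}.
\]
\end{proposition}

\begin{proof}
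The axis \(\{y=0\}\) has zero capacity, so
\(C_c^\infty(\Omega\setminus\{y=0\})\) is dense in \(H_0^1(\Omega)\). The
number in question is therefore the dimension of some subspace of
\(C_c^\infty(\Omega\setminus\{y=0\})\) on which \(\|u\|^2-\|\nabla u\|^2\)
is positive definite. Expand an element of this subspace in an orthonormal
basis of harmonics,
\[
u=r^{(3-k)/2}\sum_Yv_Y(r,z)\,Y,\qquad v_Y\in C_c^\infty(\Sigma).
\]
We have \(\tilde t_\ell=t_\ell+(k-1)(k-3)/4\). Writing \(\ell(Y)\) for the
degree of \(Y\), we obtain from \eqref{eq:sector}, an integration by parts,
and Plancherel's theorem
\begin{align*}
\|u\|^2-\|\nabla u\|^2
&=\sum_Y\Bigl(\|rv_Y\|^2-\|\nabla(rv_Y)\|^2
 -\tilde t_{\ell(Y)}\|v_Y\|^2\Bigr)\\
&\le\sum_Y\bigl\langle v_Y,(K_1-\tilde t_{\ell(Y)})v_Y\bigr\rangle .
\end{align*}
The norms on the right are those of \(L^2(\R^{1+m})\). Thus the dimension is
at most the number of positive eigenvalues of
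\(\bigoplus_Y(K_1-\tilde t_{\ell(Y)})\), which is the stated sum.
\end{proof}

\subsection{The Weyl term}

For \(\zeta\in\R^m\) with \(|\zeta|<1\), write
\(\varkappa=\sqrt{1-|\zeta|^2}\); if \(m=0\), put \(\varkappa=1\). For a
continuous function \(\psi=\psi(x)\) on \([0,\infty)\), define
\[
\cI[\psi]:=\frac1{(2\pi)^m}\int_\Sigma\int_{|\zeta|<1}
\varkappa\,\psi(\varkappa r)\,d\zeta\,dr\,dz .
\]
The functional \(\cI\) is linear and preserves order. Put
\(w_k:=k\omega_k^2/(2\pi)^k\), so that
\begin{equation}
12\,w_5=\frac8{15\pi},\qquad 60\,w_6=\frac5{32}.
\label{eq:w}
\end{equation}
The volume element of \(\Omega\) projects to \(k\omega_kr^{k-1}dr\,dz\), and
\(\int_{|\zeta|<1}\omega_k\varkappa^k\,d\zeta=\omega_d\). Since
\(\eta(\varkappa r)\ge\eta(r)\), it follows that
\begin{equation}
\cI[w_kx^{k-1}]=\cW_\Omega(1),
\qquad
\cI[w_kx^{k-1}\eta(x)]\ge\cR_\Omega(1).
\label{eq:weyl}
\end{equation}

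\section{Common estimates for the truncated multiplier}
\label{sec:common}

For \(\beta\ge0\), define
\[
g_\beta(u):=\frac1{2\pi}\int_{-1}^1(1-\tau^2)^\beta e^{iu\tau}\,d\tau,
\qquad
c_\beta:=g_\beta(0),
\qquad
Q_\beta(x):=\int_0^x(x-u)^{2\beta}g_\beta(u)^2\,du .
\]
The function \(g_\beta\) is real and even, and \(|g_\beta|\le c_\beta\).

\subsection{The operator in frequency space}

Write \(\xi=(\tau,\zeta)\), and let \(\mathcal H\) be the \(L^2\) space of
the unit ball in \(\R^{1+m}\). Inner products are linear in the second
argument. Fix \(\beta\ge1\), and for \(r>0\) put
\[
e_r^\zeta(\tau):=\frac{r^\beta(\varkappa^2-\tau^2)_+^{\beta/2}}{\sqrt{2\pi}}
\,e^{-ir\tau},
\qquad
e_{r,z}(\tau,\zeta):=\frac{e^{-iz\cdot\zeta}}{(2\pi)^{m/2}}\,e_r^\zeta(\tau).
\]
Let \(Vv=\int_\Sigma v(r,z)e_{r,z}\,dr\,dz\). Then \(V^*V=K_\beta\), while
\begin{equation}
T:=VV^*=\int_\Sigma\langle e_{r,z},\cdot\,\rangle\,e_{r,z}\,dr\,dz .
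\label{eq:T}
\end{equation}
Thus \(T\) and \(K_\beta\) have the same nonzero eigenvalues, with
multiplicity. The advantage of \(T\) is that it increases with \(\Sigma\).

\subsection{Sweeping the profile}

If \(\Phi'\) is operator monotone, the trace of \(\Phi\) of a principal
submatrix is a supermodular function of the index set \cite{AHP,FG}. The
first half of the next proof is a continuous form of that principle, applied
to the sets \(\{r<t\}\).

\begin{proposition}[Trace inequality]
\label{prop:sweep}
Let \(\beta\ge1\). Suppose that \(\Phi\in C^1[0,\infty)\), that
\(\Phi(0)=\Phi'(0)=0\), and that \(\Phi'\) is operator monotone. Then
\begin{equation}
\tr\Phi(K_\beta)\le
\cI\Bigl[c_\beta x^{2\beta}\,\Phi'\bigl(Q_\beta(x)/c_\beta\bigr)\Bigr].
\label{eq:sweep}
\end{equation}
In particular,
\begin{equation}
\tr K_\beta^2\le\cI\bigl[2x^{2\beta}Q_\beta(x)\bigr].
\label{eq:HS}
\end{equation}
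\end{proposition}

\begin{proof}
Let \(T_t\) be the integral \eqref{eq:T} taken over \(\Sigma\cap\{r<t\}\).
Let \(S_t\) be the same integral over the slab \((0,t)\times\R^m\),
understood as a quadratic form. Plancherel's theorem in \(z\) gives
\[
\langle\psi,S_t\psi\rangle
=\int_{|\zeta|<1}\int_0^t
\bigl|\langle e_r^\zeta,\psi(\cdot,\zeta)\rangle\bigr|^2\,dr\,d\zeta .
\]
Hence \(S_t\) is bounded, and it is the direct integral over \(\zeta\) of
the operators
\[
S_t^\zeta:=\int_0^t\langle e_r^\zeta,\cdot\,\rangle\,e_r^\zeta\,dr
\qquad\text{on }L^2(-\varkappa,\varkappa).
\]
Clearly \(0\le T_t\le S_{t'}\) whenever \(t\le t'\).

The function \(\Phi\) is convex. For trace-class operators \(A,B\ge0\),
Klein's inequality reads
\begin{equation}
\tr\Phi(B)-\tr\Phi(A)\le\tr\bigl(\Phi'(B)(B-A)\bigr).
\label{eq:klein}
\end{equation}
Indeed, if \(\psi\) is a unit vector with \(B\psi=b\psi\), then
\[
\langle\psi,\Phi(A)\psi\rangle\ge\Phi(\langle\psi,A\psi\rangle)
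\ge\Phi(b)+\Phi'(b)\langle\psi,(A-B)\psi\rangle ,
\]
and we sum over an eigenbasis of \(B\).

Fix \(\delta>0\), apply \eqref{eq:klein} with \(A=T_{(i-1)\delta}\) and
\(B=T_{i\delta}\), and sum over \(i\ge1\). The left sides telescope to
\(\tr\Phi(T)\). If \((i-1)\delta\le r<i\delta\), then
\(T_{i\delta}\le S_{r+\delta}\), and so
\(\Phi'(T_{i\delta})\le\Phi'(S_{r+\delta})\). Therefore
\begin{align*}
\tr\Phi(K_\beta)
&\le\int_\Sigma\langle e_{r,z},\Phi'(S_{r+\delta})e_{r,z}\rangle\,dr\,dz\\
&=\frac1{(2\pi)^m}\int_\Sigma\int_{|\zeta|<1}
\langle e_r^\zeta,\Phi'(S_{r+\delta}^\zeta)e_r^\zeta\rangle\,d\zeta\,dr\,dz\\
&\le\frac1{(2\pi)^m}\int_\Sigma\int_{|\zeta|<1}
\|e_r^\zeta\|^2\,
\Phi'\!\left(
\frac{\langle e_r^\zeta,S_{r+\delta}^\zeta e_r^\zeta\rangle}{\|e_r^\zeta\|^2}
\right)d\zeta\,dr\,dz .
\end{align*}
The last step is Jensen's inequality for the concave function \(\Phi'\). The
integrand is bounded uniformly for \(\delta\le1\), so we may let
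\(\delta\downarrow0\).

Finally,
\(\langle e_r^\zeta,e_{r'}^\zeta\rangle
=(rr')^\beta\varkappa^{2\beta+1}g_\beta(\varkappa(r-r'))\). With
\(x=\varkappa r\), this gives
\[
\|e_r^\zeta\|^2=\varkappa\,c_\beta x^{2\beta},
\qquad
\langle e_r^\zeta,S_r^\zeta e_r^\zeta\rangle
=\int_0^r|\langle e_r^\zeta,e_{r'}^\zeta\rangle|^2\,dr'
=\varkappa\,x^{2\beta}Q_\beta(x).
\]
This proves \eqref{eq:sweep}. The choice \(\Phi(s)=s^2\) gives
\eqref{eq:HS}.
\end{proof}

\subsection{Bounds for the one-sided integrals}

\begin{lemma}
\label{lem:Q}
We have \(c_1=2/(3\pi)\), and for every \(x>0\),
\begin{align}
Q_1(x)&\le\min\left\{\frac{4x^3}{27\pi^2},\
\frac{4x^2}{15\pi}-\frac{2x}{\pi^2}+\frac2{3\pi}\right\},
\label{eq:Q1}\\
Q_{5/4}(x)&\le\sqrt x\,\min\left\{\frac{2x^3}{175},\
\frac{5x^2}{64}-0.2415\,x+\frac{375}{1024}\right\}.
\label{eq:Q54}
\end{align}
\end{lemma}

The proof is in Appendix \ref{app:moments}. The negative linear terms are
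the gain produced by the sweep.

\section{Balls in dimensions three and four}
\label{sec:low}

In this section \(\Omega=B_1^d\) with \(d=k\in\{3,4\}\), so that
\(\Sigma=(0,1)\). Put \(E=x^2\) and \(\mathcal N_d(x):=\NN_{B_1^d}(x^2)\). We
prove
\begin{equation}
\mathcal N_d(x)\ge W_d(x)\bigl(1+\eta(x)\bigr)\qquad(x>0),
\label{eq:low}
\end{equation}
where \(W_3(x)=2x^3/(9\pi)\) and \(W_4(x)=x^4/64\).

\subsection{Low frequencies}

As in \cite{Li}, we begin with harmonic polynomials. A homogeneous one of
degree \(\ell\) has Rayleigh quotient \(\ell(2\ell+d)\), and different
degrees are orthogonal for both forms in the quotient. Hence
\(\mathcal N_d(x)\ge A_d(\ell)\) if \(x^2>\ell(2\ell+d)\). This gives the
following bounds.
\[
\begin{array}{c|c|c}
x^2\in&\mathcal N_3\ge&W_3\le\\ \hline
(0,5]&1&0.8\\
(5,14]&4&3.8\\
(14,25]&9&8.85
\end{array}
\qquad\qquad
\begin{array}{c|c|c}
x^2\in&\mathcal N_4\ge&W_4\le\\ \hline
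(0,6]&1&0.6\\
(6,16]&5&4\\
(16,25]&14&10
\end{array}
\]
Since \(1+\eta\le66/65\), inequality \eqref{eq:low} holds for \(x\le5\).

\subsection{Cosine trials}

Now let \(x\ge5\). We use the orthonormal system \(\chi_0=1\),
\(\chi_n(r)=\sqrt2\cos(\pi nr)\) in \(L^2(0,1)\); cosine trials also appear,
for shells, in \cite{LiN}. Put
\[
\theta_n:=(x^2-\pi^2n^2)_+^{1/2},
\qquad
\rho_{j,n}:=\int_0^1r^j\chi_n(r)^2\,dr .
\]
Only indices with \(\pi n<x\) are used. There are at most \(x/\pi+1\) of
them, and they include \(n=0,1\). We have \(\rho_{j,0}=1/(j+1)\) and
\(\fa[\chi_0]=\theta_0^2/d\). For \(n\ge1\) and \(j=2,3\), direct
integration gives
\begin{equation}
\rho_{j,n}=\frac1{j+1}+\frac j{4\pi^2n^2},
\qquad
\fa[\chi_n]=\theta_n^2\,\rho_{d-1,n}+\frac{d-1}2 .
\label{eq:cos}
\end{equation}
Appendix \ref{app:sums} shows that
\begin{equation}
\Bigl|\sum_{n\ge0}\theta_n^2-\frac{2x^3}{3\pi}-\frac{x^2}2\Bigr|
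\le\frac{\pi x}6,
\qquad
\sum_{n\ge0}\theta_n^3\ge\frac{3x^4}{16}+\frac{x^3}2-\frac{3\pi x^2}{16}.
\label{eq:sums}
\end{equation}

\subsection{Dimension three}

Here the \(\chi_n\) are \(\fb\)-orthonormal and \(A_3(\ell-1)=\ell^2\). The
pair \(p=1-1/x\), \(q=p(x-1)/4\) is admissible, because
\[
\ell^2-p\,\ell(\ell+1)+q=\frac1x\Bigl(\ell-\frac{x-1}2\Bigr)^2 .
\]
By \eqref{eq:cos}, the difference \(\fa[\chi_n]-\theta_n^2/3\) is
nonnegative, and for \(n=1\) it equals \(x^2/(2\pi^2)+1/2\). Proposition
\ref{prop:trial} and \eqref{eq:sums} now give
\begin{align*}
\mathcal N_3(x)
&\ge\Bigl(1-\frac1x\Bigr)\Bigl[W_3(x)+\frac{x^2}6-\frac{\pi x}{18}
+\frac{x^2}{2\pi^2}+\frac12-\frac{x-1}4\Bigl(\frac x\pi+1\Bigr)\Bigr]\\
&\ge\Bigl(1-\frac1x\Bigr)\bigl[W_3(x)+0.137x^2-0.345x+0.75\bigr].
\end{align*}
Since \(W_3(x)/x<0.071x^2\) and \(x\ge5\),
\[
\mathcal N_3(x)-W_3(x)\ge0.066x^2-0.482x+0.94>0.002x^2>W_3(x)\eta(x).
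\]

\subsection{Dimension four}

With \(\nu=\ell+1\), we have \(t_\ell=\nu^2-1\) and
\(3A_4(\ell-1)=\nu^3-\frac32\nu^2+\frac12\nu\). For \(\sigma\ge0\),
\[
3A_4(\ell-1)-\tfrac32\sigma t_\ell+\tfrac12\sigma^3+\tfrac32\sigma^2
=\tfrac12(\nu-\sigma-1)^2(2\nu+\sigma+1)+\tfrac12(\nu-1)\ge0 .
\]
Thus \((\sigma/2,\ \sigma^3/6+\sigma^2/2)\) is admissible.

Let \(\sigma_j>0\) be the eigenvalues of the Gram matrix of the functions
\(\theta_n^{1/2}\chi_n\) for the form \(\fb[f]=\int_0^1|f|^2r\,dr\), and let
\((u_{jn})_n\) be corresponding real orthonormal eigenvectors. The functions
\(f_j=\sigma_j^{-1/2}\sum_nu_{jn}\theta_n^{1/2}\chi_n\) are
\(\fb\)-orthonormal, and
\[
\sum_j\sigma_j\,\fa[f_j]=\sum_n\theta_n\,\fa[\chi_n].
\]
The \(\sigma_j\) are the nonzero eigenvalues of \(BAB\) on \(L^2(0,1)\),
where \(A\) is multiplication by \(r\) and \(B\chi_n=\theta_n^{1/2}\chi_n\).
Hence \eqref{eq:ALT}, with \(q=1\), gives
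\(\sum_j\sigma_j^i\le\sum_n\theta_n^i\rho_{i,n}\) for \(i=2,3\). By
Proposition \ref{prop:trial} and \eqref{eq:cos},
\[
3\mathcal N_4(x)\ge
\sum_{n\ge0}\Bigl(\frac{\theta_n^3}4-\frac{\theta_n^2}2\Bigr)
+\sum_{n\ge1}\Bigl(\frac{3(\theta_n^3-\theta_n^2)}{4\pi^2n^2}
+\frac94\theta_n\Bigr).
\]
Every term of the last sum is nonnegative, since \(\theta^2-\theta\ge-1/4\).
Moreover \(\theta_1\ge3x/4\ge15/4\), so the first term is at least
\[
\frac3{4\pi^2}\cdot\frac{11}{15}\cdot\frac{27}{64}\,x^3+\frac{27}{16}\,x
\ge0.0235x^3+\frac{27}{16}\,x .
\]
Inserting \eqref{eq:sums}, we find
\[
3\bigl(\mathcal N_4(x)-W_4(x)\bigr)\ge0.042x^3-0.4x^2+1.4x
=0.002x^3+x\bigl(0.04(x-5)^2+0.4\bigr).
\]
As \(3W_4(x)\eta(x)<0.001x^3\), this completes the proof of \eqref{eq:low}.

\section{\texorpdfstring{The Neumann inequality in dimensions
\(d\ge5\)}{The Neumann inequality in dimensions d>=5}}
\label{sec:neumann}

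Let \(k=5\) and \(E=1\). Define \(\Phi\) on \([0,\infty)\) by
\[
\Phi(0)=0,\qquad \Phi'(s)=2s+\sqrt{9s+4}-2 .
\]
It satisfies the hypotheses of Proposition \ref{prop:sweep}. Since
\(\max\{2,3\sqrt s\}\le\sqrt{9s+4}\le2+\frac94s\),
\begin{equation}
\Phi(s)\ge\max\{0,\ s^2+2s^{3/2}-2s\},
\qquad
\Phi'(s)\le\frac{17}4s .
\label{eq:Phi}
\end{equation}

\subsection{The angular staircase}

\begin{lemma}
\label{lem:stair5}
For every \(s\ge0\), the pair \((s/6,\ \Phi(s)/12)\) is admissible.
\end{lemma}

\begin{proof}
Put \(n=\ell+1\). Then \(t_\ell=(n-1)(n+2)\) and
\(12A_5(\ell-1)=n^2(n^2-1)\), so we must show that
\[
G:=n^2(n^2-1)-2s(n-1)(n+2)+\Phi(s)\ge0 .
\]
Suppose that \(s\le1\). The claim is clear for \(n=1\), and for \(n\ge2\) it
follows from \(2(n+2)\le n^2(n+1)\). If \(s=v^2\) with \(v\ge1\), then
\eqref{eq:Phi} gives
\begin{align*}
G&\ge(v^2-n^2)^2+2v^2(v-n)+2v^2-n^2\\
&=\Bigl(v^2-n^2+\frac{v+1}2\Bigr)^2+v(v-n)^2+\frac{(v-1)(3v+1)}4\ge0 .
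\qedhere
\end{align*}
\end{proof}

\subsection{The trial functions}

\begin{lemma}
\label{lem:trial5}
We have \(12\,\NN_\Omega(1)\ge24\,\cW_\Omega(1)-\tr\Phi(K_1)\).
\end{lemma}

\begin{proof}
Take \(\beta=1\) in \eqref{eq:T}. For \(P=(r,z)\) we have
\(e_P=r\varepsilon_P\), where
\[
\varepsilon_P(\xi):=(2\pi)^{-(m+1)/2}(1-|\xi|^2)^{1/2}e^{-iP\cdot\xi}.
\]
For \(\psi\in\mathcal H\), the function
\(P\mapsto\langle\varepsilon_P,\psi\rangle\) is the inverse Fourier
transform of a compactly supported function, so it is real analytic on
\(\R^{1+m}\). If \(T\psi=0\), this function vanishes on the open set
\(\Sigma\), and hence \(\psi=0\). Thus \(\mathcal H\) has an orthonormal
basis \((\psi_j)\) with \(T\psi_j=s_j\psi_j\) and \(s_j>0\).

The functions
\[
f_j(P):=s_j^{-1/2}\langle\varepsilon_P,\psi_j\rangle
\]
are smooth on \(\R^{1+m}\). They are \(\fb\)-orthonormal, because
\[
\int_\Sigma\overline{f_i}\,f_j\,r^2\,dr\,dz
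=(s_is_j)^{-1/2}\langle\psi_i,T\psi_j\rangle=\delta_{ij}.
\]
Parseval's identity gives, at every point \(P\),
\[
\sum_js_j|f_j(P)|^2=\|\varepsilon_P\|^2,
\qquad
\sum_js_j|\nabla f_j(P)|^2=\bigl\||\xi|\varepsilon_P\bigr\|^2 .
\]
Integrate both identities against \(r^4\) over \(\Sigma\) and subtract.
Since
\(\frac1{2\pi}\int(\varkappa^2-\tau^2)_+^2\,d\tau=\frac8{15\pi}\varkappa^5\),
equations \eqref{eq:w} and \eqref{eq:weyl} yield
\[
\sum_js_j\,\fa[f_j]
=\int_\Sigma r^4\,dr\,dz\int\frac{(1-|\xi|^2)_+^2}{(2\pi)^{m+1}}\,d\xi
=\cI\Bigl[\frac{8x^4}{15\pi}\Bigr]=12\,\cW_\Omega(1),
\]
and the series converges absolutely. By Proposition \ref{prop:trial} and
Lemma \ref{lem:stair5},
\[
12\,\NN_\Omega(1)\ge\sum_{j\le J}\bigl(2s_j\,\fa[f_j]-\Phi(s_j)\bigr)
\]
for every \(J\). Let \(J\to\infty\).
\end{proof}

\subsection{Completion of the Neumann proof}

\begin{lemma}
\label{lem:scalar5}
For every \(x>0\),
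\[
\Phi'\bigl(Q_1(x)/c_1\bigr)\le\tfrac45x^2\bigl(1-\eta(x)\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Q1}, the number \(\sigma=Q_1(x)/c_1\) satisfies
\[
\sigma\le\min\Bigl\{\frac{2x^3}{9\pi},\ \frac25x^2-\frac3\pi x+1\Bigr\}.
\]
For \(x\le2\), the first bound and \eqref{eq:Phi} give
\[
\Phi'(\sigma)\le\frac{17}{9\pi}x^2<\frac45\cdot\frac{64}{65}\,x^2 ,
\]
which is enough. For \(x\ge2\), the second bound gives
\[
9\sigma+4\le\frac{18}5x^2-\frac{27}\pi x+13\le\frac{18}5x^2 ,
\]
and therefore
\[
\Phi'(\sigma)\le\frac45x^2-\Bigl(\frac6\pi-\frac6{\sqrt{10}}\Bigr)x .
\]
The coefficient in parentheses exceeds \(0.0124>4/325\), whereas
\(\frac45x^2\eta(x)\le4x/325\).
\end{proof}

Since \(\frac45c_1=12w_5\), Proposition \ref{prop:sweep}, Lemma
\ref{lem:scalar5}, and \eqref{eq:weyl} give
\[
\tr\Phi(K_1)\le12\,\cI\bigl[w_5x^4(1-\eta(x))\bigr]
\le12\bigl(\cW_\Omega(1)-\cR_\Omega(1)\bigr).
\]
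With Lemma \ref{lem:trial5}, this proves
\begin{equation}
\NN_\Omega(1)\ge\cW_\Omega(1)+\cR_\Omega(1).
\label{eq:N1}
\end{equation}

\section{\texorpdfstring{The Dirichlet inequality in dimensions
\(d\ge6\)}{The Dirichlet inequality in dimensions d>=6}}
\label{sec:dirichlet}

Let \(k=6\), and let \(n_\Omega\) be the number of Dirichlet eigenvalues of
\(\Omega\) strictly below \(1\).

\subsection{The angular staircase}

\begin{lemma}
\label{lem:stair6}
For every \(\ell\ge0\), we have
\(60A_6(\ell)\le\tilde t_\ell^{\,5/2}+\frac{13}5\tilde t_\ell^{\,2}\).
\end{lemma}

\begin{proof}
Put \(\nu=\ell+2\), so that \(\tilde t_\ell=\nu^2-\frac14\). By
\eqref{eq:A},
\[
60A_6(\ell)=(\nu-1)\nu(\nu+1)(\nu+2)\bigl(\nu+\tfrac12\bigr)
=\nu^5+\tfrac52\nu^4-\tfrac52\nu^2-\nu .
\]
Bernoulli's inequality gives \(\tilde t_\ell^{\,5/2}\ge\nu^5-\frac58\nu^3\)
and \(\tilde t_\ell^{\,2}\ge\nu^4-\frac12\nu^2\). The difference of the two
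sides is therefore at least
\[
\nu^2\Bigl(\frac{\nu^2}{10}-\frac{5\nu}8+\frac65\Bigr)+\nu .
\]
The quadratic in parentheses has discriminant \(25/64-12/25<0\), so it is
positive.
\end{proof}

Inequality \eqref{eq:ALT}, with \(B=X\), \(A=M\), \(p=5/4\), and \(q=2\),
gives \(\tr K_1^{5/2}\le\tr K_{5/4}^2\). Combining this with Proposition
\ref{prop:dir}, Lemma \ref{lem:stair6}, and \eqref{eq:HS}, we obtain
\begin{equation}
60\,n_\Omega\le\tr K_1^{5/2}+\tfrac{13}5\tr K_1^2\le\cI\bigl[x^5Z(x)\bigr],
\qquad
Z(x):=\frac{2Q_{5/4}(x)}{x^{5/2}}+\frac{26\,Q_1(x)}{5x^3}.
\label{eq:Z}
\end{equation}

\subsection{Completion of the Dirichlet proof}

\begin{lemma}
\label{lem:scalar6}
For every \(x>0\), we have \(Z(x)\le\frac5{32}\bigl(1-\eta(x)\bigr)\).
\end{lemma}

\begin{proof}
For \(x\le3\), the first bounds in \eqref{eq:Q1} and \eqref{eq:Q54} give
\[
Z(x)\le\frac{12}{175}+\frac{104}{135\pi^2}<0.147
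<\frac2{13}=\frac5{32}\cdot\frac{64}{65}.
\]
For \(x\ge3\), the second bounds give
\begin{align*}
Z(x)&\le\frac5{32}-\Bigl(0.483-\frac{104}{75\pi}\Bigr)\frac1x
-\Bigl(\frac{52}{5\pi^2}-\frac{375}{512}\Bigr)\frac1{x^2}
+\frac{52}{15\pi x^3}\\
&\le\frac5{32}-\frac1x\Bigl(0.041+\frac{0.32}x-\frac{1.11}{x^2}\Bigr).
\end{align*}
Since \(1.11/x^2\le0.37/x\), the last parenthesis is at least
\(0.041-0.05/3>0.02\). On the other hand, \(\frac5{32}\eta(x)<0.003/x\).
\end{proof}

Lemma \ref{lem:scalar6}, together with \eqref{eq:Z}, \eqref{eq:w}, and
\eqref{eq:weyl}, proves
\begin{equation}
n_\Omega\le\cW_\Omega(1)-\cR_\Omega(1).
\label{eq:D1}
\end{equation}

\section{Scaling to arbitrary energies}
\label{sec:scaling}

Replacing \(\Omega\) by \(\sqrt E\,\Omega\) divides all Rayleigh quotients by
\(E\). It also gives
\[
\cW_{\sqrt E\,\Omega}(1)=\cW_\Omega(E),
\qquad
\cR_{\sqrt E\,\Omega}(1)=\cR_\Omega(E).
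\]
Thus \eqref{eq:N1} is equivalent to Theorem \ref{thm:main}(i). Likewise,
\eqref{eq:D1} gives \(\ND_\Omega(E)\le\cW_\Omega(E')-\cR_\Omega(E')\) for
every \(E'>E\). Letting \(E'\downarrow E\) proves Theorem
\ref{thm:main}(ii).

For \(d\ge5\), Theorem \ref{thm:balls} follows from Theorem
\ref{thm:main}(i), because \(|y|\le R\) on \(B_R^d\) and \(\eta\) decreases.
For \(d=3,4\) it is \eqref{eq:low} after scaling. For \(d=2\) it follows
from \eqref{eq:disk}, since \(W_2(x)\eta(x)\le x/260<5x/1008\).

\subsection{Consequences}

Write \(0=\mu_1\le\mu_2\le\cdots\) for the Neumann eigenvalues, when that
spectrum is discrete, and \(\lambda_1\le\lambda_2\le\cdots\) for the
Dirichlet eigenvalues.

\begin{corollary}[Eigenvalue form]
Let \(n\ge1\) and \(E_n=4\pi^2n^{2/d}(\omega_d|\Omega|)^{-2/d}\). If
\(\Omega\) is \(O(5)\)-invariant and has discrete Neumann spectrum, then
\(\mu_{n+1}<E_n\). If \(\Omega\) is \(O(6)\)-invariant, then
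\(\lambda_n>E_n\).
\end{corollary}

\begin{proof}
Since \(\cW_\Omega(E_n)=n\), Theorem \ref{thm:main} gives
\(\NN_\Omega(E_n)>n\) in the first case and \(\ND_\Omega(E_n)<n\) in the
second.
\end{proof}

\begin{corollary}[Sets built from balls]
Let \(\Omega\subset\R^d\) be a nonempty open set obtained from \(n\) open or
closed balls, with arbitrary centres and radii, by unions, intersections,
and differences. Then \(\Omega\) satisfies the strict Neumann Pólya
inequality if \(n\le d-4\), and both strict inequalities if \(n\le d-5\).
\end{corollary}

\begin{proof}
The centres lie in an affine subspace of dimension \(n-1\). After a rigid
motion, \(\Omega\) is therefore \(O(d-n+1)\)-invariant.
\end{proof}

\begin{corollary}[Tiles of invariant sets]
Suppose that finitely many disjoint congruent copies of an open set
\(\Omega'\) are contained in \(\Omega\) and fill it up to a null set. Then
\(\Omega'\) satisfies the strict Neumann Pólya inequality if \(\Omega\) is
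\(O(5)\)-invariant, and both strict inequalities if \(\Omega\) is
\(O(6)\)-invariant.
\end{corollary}

\begin{proof}
We use the bracketing argument of \cite[Theorem~1.8]{FLPS}. If there are
\(p\) copies, then \(p\,\NN_{\Omega'}\ge\NN_\Omega\),
\(p\,\ND_{\Omega'}\le\ND_\Omega\), and \(p\,\cW_{\Omega'}=\cW_\Omega\).
\end{proof}

\appendix

\section{Constants and auxiliary estimates}
\label{app}

\subsection{Moments of the kernels}
\label{app:moments}

We prove Lemma \ref{lem:Q}. For \(\beta\ge1\), put
\(m_i(\beta)=\int_0^\infty u^ig_\beta(u)^2\,du\). Plancherel's theorem gives
\[
m_0(\beta)=\frac1{4\pi}\int_{-1}^1(1-\tau^2)^{2\beta}d\tau,
\qquad
m_2(\beta)=\frac{\beta^2}{\pi}\int_{-1}^1\tau^2(1-\tau^2)^{2\beta-2}d\tau .
\]
Integration by parts in the definition of \(g_\beta\) gives
\begin{equation}
2\beta g_{\beta-1}'=-ug_\beta,
\qquad
ug_\beta'+(2\beta+1)g_\beta=2\beta g_{\beta-1}.
\label{eq:rec}
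\end{equation}
Consequently,
\[
\bigl(4\beta^2g_{\beta-1}^2+u^2g_\beta^2\bigr)'=-4\beta\,ug_\beta^2 .
\]
The expression in parentheses equals
\(4\beta^2\bigl(g_{\beta-1}^2+(g_{\beta-1}')^2\bigr)\), which tends to zero
at infinity by the Riemann--Lebesgue lemma. Hence
\(m_1(\beta)=\beta c_{\beta-1}^2\).

Direct integration gives \(c_0=1/\pi\) and \(c_1=2/(3\pi)\). The beta
integral gives
\[
c_{1/4}=\frac{\Gamma(1/4)^2}{6\sqrt2\,\pi^{3/2}}\in(0.278,\,0.28),
\]
and \eqref{eq:rec} at \(u=0\) gives \(c_{5/4}=\frac57c_{1/4}<\frac15\). We
thus have
\[
\begin{array}{c|cccc}
\beta&c_\beta&m_0&m_1&m_2\\ \hline
1&2/(3\pi)&4/(15\pi)&1/\pi^2&2/(3\pi)\\
5/4&<1/5&5/64&>0.0966&25/128
\end{array}
\]

From \(|g_\beta|\le c_\beta\) we get
\(Q_\beta(x)\le c_\beta^2x^{2\beta+1}/(2\beta+1)\). This is the first bound
in each of \eqref{eq:Q1} and \eqref{eq:Q54}. For \(v\ge0\), Taylor's formula
gives
\[
(1-v)_+^{2\beta}\le1-2\beta v+\beta(2\beta-1)v^2 ,
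\]
because the derivative of the left side is Lipschitz with constant
\(2\beta(2\beta-1)\). Put \(v=u/x\) and integrate against \(g_\beta(u)^2\)
over \((0,\infty)\). Then
\[
Q_\beta(x)\le x^{2\beta-2}
\bigl(m_0x^2-2\beta m_1x+\beta(2\beta-1)m_2\bigr),
\]
and the table gives the two remaining bounds. \qed

\subsection{Two lattice sums}
\label{app:sums}

We prove \eqref{eq:sums} for \(x\ge5\). Put
\(a=\pi(\lfloor x/\pi\rfloor+\frac12)\), so that \(|a-x|\le\pi/2\). The
formula for a sum of squares gives
\[
\sum_{n\ge0}\theta_n^2-\frac{2x^3}{3\pi}-\frac{x^2}2
=\frac{\pi a}{12}-\frac{(a-x)^2(a+2x)}{3\pi}.
\]
The right side lies between \(-\pi x/6\) and \(\pi a/12\le\pi x/6\).

For the second estimate, let \(f(t)=(x^2-\pi^2t^2)_+^{3/2}\). Then
\(\int_\R f=3x^4/8\). The derivative \(f'\) is absolutely continuous and
decreases on a single interval, from \(\frac32\pi x^2\) to
\(-\frac32\pi x^2\). With \(\{t\}\) the fractional part of \(t\), the error
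formula for the trapezoidal rule gives
\[
\sum_{n\in\mathbb Z}f(n)-\int_\R f
=\frac12\int_\R\{t\}(1-\{t\})f''(t)\,dt\ge-\frac{3\pi x^2}8 .
\]
Since \(\sum_{n\in\mathbb Z}f(n)=2\sum_{n\ge0}\theta_n^3-x^3\), the estimate
follows. \qed

\end{document}
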